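\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bp}{\mathbf p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\title{Mixing time and limit profile of long-range percolation}
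\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the random walk on the giant component of supercritical long-range percolation in a box of side $n$ in $\Z^d$, with connection probabilities asymptotic to $\beta|x-y|^{-s}$. For all $d\ge1$ and $s>d$, except $(d,s)=(1,2)$, we determine the mixing time up to a factor $1+o(1)$, together with the limit profile. The order is $n^{s-d}$ for $s<\min(d+2,2d)$, it is $n^2$ for $s>\min(d+2,2d)$, and it is $n^2/\log n$ for $s=d+2$, $d\ge3$. For $d=2$, $s=4$ the mixing time is $n^2/(\log n)^{\gamma+o(1)}$, where $\gamma=\pi^2\beta\theta^2/(2+\pi^2\beta\theta^2)$ and $\theta$ is the percolation probability. The main tool is a rigorous effective medium bound for sparse long edges.
\end{abstract}
\maketitle

\section{Introduction}

The mixing time measures how long a random walk remembers its starting point, and on a random graph it reflects the large-scale geometry. On the giant component of supercritical bond percolation in a box of side $n$ it has order $n^2$, as it does in the box itself \cite{BM}.

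In long-range percolation (LRP) the answer depends on the exponent $s$ with which the connection probabilities decay. Benjamini, Berger and Yadin \cite{BBY} considered $d=1$ with all nearest-neighbour edges open. They found $n^{s-1}$ up to powers of $\log n$ for $1<s<2$, and a lower bound of order $n^2$ for $s>2$. Crawford and Sly \cite{CS1} determined the spectral gap, again up to powers of $\log n$, for all $d$ and $d<s<\min(d+2,2d)$. Recently Mitsche and Scali \cite{MS} showed that for $s>\min(d+2,2d)$ the mixing time lies between $c_\eps n^2$ and $C_\eps n^2$ with probability $1-\eps$. We know of no earlier determination of the mixing time at $s=d+2$, $d\ge2$. Here we obtain exact asymptotics in all these cases.

\subsection{Model and main results}
Let $s>d\ge1$ and $\alpha=s-d$. Each pair $e=\{x,y\}\subset\Z^d$ is open ($\omega_e=1$), independently, with probability $\bp_e=1-e^{-\beta\mathsf J(y-x)}$. The kernel $\mathsf J\ge0$ is invariant under the symmetries of $\Z^d$, and $\mathsf J(z)\sim|z|^{-s}$ for the Euclidean norm. We assume $\beta>\beta_c$. We also allow the \emph{nearest-neighbour variant}, in which $\beta>0$ is arbitrary and all edges of length one are open. For $d=1$, $s>2$ only this variant percolates. The infinite cluster $\cC_\infty$ is unique \cite{AKN}, and we set
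\[
\theta=\bP(0\in\cC_\infty),\qquad \mathsf m=\bE\big[\deg(0)\one_{\{0\in\cC_\infty\}}\big].
\]

Let $\cC_n$ be the largest cluster of the graph induced on $\Lambda_n=[-n/2,n/2]^d\cap\Z^d$. The walk on $\cC_n$ jumps at rate one to a uniformly chosen neighbour, and $\pi_n$ is its stationary measure. Let $\mathsf d_n(t)$ be its total variation distance from $\pi_n$ at time $t$, from the worst starting point. Let $T_{\rm mix}(\eps)=\inf\{t:\mathsf d_n(t)\le\eps\}$, and let $T_{\rm rel}$ be the inverse spectral gap.

Write $R_r\in(0,\infty]$ for the effective resistance from $0$ to $\{|x|>r\}$, and $R'_r$ for an independent copy. Put
\[
\kappa(r)=\bE\Big[\frac1{1+R_r+R_r'}\Big],\qquad \kappa=\lim_{r\to\infty}\kappa(r),\qquad
\sigma(r)=\frac{\beta|\mathbb S^{d-1}|}{2d}\int_1^r\kappa(t)\frac{dt}t .
\]
The function $\kappa(\cdot)$ is non-increasing. There are three regimes, and in each we define a conductance scale
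\[
\Sigma_n=\begin{cases}
\beta\kappa\,n^{d-\alpha},& s<\min(d+2,2d)\quad(\textbf{stable}),\\
\sigma(n)\,n^{d-2},& s=d+2,\ d\ge2\quad(\textbf{critical}),\\
\sigma\,n^{d-2},& s>\min(d+2,2d)\quad(\textbf{diffusive}).
\end{cases}
\]
The constant $\sigma$ is the usual effective conductivity, defined in Section~\ref{sec:diff} for $d\ge2$ and in Section~\ref{sec:d1} for $d=1$. We call $d=2$, $s=4$ the \textbf{planar critical case}. In all other stable or critical cases $s<2d$.

The limiting process lives on $\square=[-\frac12,\frac12)^d$. Its Dirichlet form on $L^2(\square)$, with maximal domain, is
\[
\cA(u)=\frac12\iint_{\square^2}\frac{(u(x)-u(y))^2}{|x-y|^{s}}\,dx\,dy\quad\text{(stable regime)},\qquad
\cA(u)=\int_\square|\nabla u|^2\quad\text{(otherwise)}.
\]
Thus it is a reflected $\alpha$-stable process or a reflected Brownian motion. Let $(P_t)$ be its semigroup and $\lambda_1$ its spectral gap. Let $\mathsf d(t)=\frac12\sup_h\|P_th-1\|_1$, the supremum being over probability densities. This is a continuous decreasing bijection from $(0,\infty)$ to $(0,1)$.

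\begin{thm}\label{thm:main}
Let $s>d\ge1$ with $(d,s)\ne(1,2)$. Then $\Sigma_n>0$ for $n\ge2$. With $t_n=\mathsf m\,n^d/\Sigma_n$, for all $t>0$ and $\eps\in(0,1)$, the following limits hold in $\bP$-probability:
\[
\mathsf d_n(t\,t_n)\to\mathsf d(t),\qquad \frac{T_{\rm mix}(\eps)}{t_n}\to\mathsf d^{-1}(\eps),\qquad \frac{T_{\rm rel}}{t_n}\to\frac1{\lambda_1}.
\]
\end{thm}

In particular there is no cutoff. We shall see that $\kappa>0$ when $s<2d$, so for $d\ge3$ and $s=d+2$ the scale $t_n$ is asymptotic to a constant times $n^2/\log n$. In the plane the power of the logarithm varies with $\beta$.

\begin{thm}\label{thm:planar}
Let $d=2$, $s=4$ and $\gamma=\dfrac{\pi^2\beta\theta^2}{2+\pi^2\beta\theta^2}$. Then $\kappa(r)=(\log r)^{\gamma-1+o(1)}$, and hence
\[
t_n=\frac{n^2}{(\log n)^{\gamma+o(1)}}.
\]
Moreover, conditionally on $0\in\cC_\infty$, $\log R_r/\log\log r\to1-\gamma$ in probability.
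\end{thm}

\begin{obs}
We do not treat $(d,s)=(1,2)$. In the nearest-neighbour variant of that model resistances grow like a $\beta$-dependent power, and the heat kernel fluctuates on large scales \cite{DFH,FHK}. We do not expect a deterministic profile there. Nor do we know whether the $o(1)$ in the exponents of Theorem~\ref{thm:planar} can be replaced by a constant factor.
\end{obs}

\subsection{Overview of the proof and related work}
A long edge is in series with the resistances from its two endpoints to the rest of the network. An edge of length $r$ should therefore conduct on average like $\kappa(r)$ rather than like $1$. This is the effective medium approximation of the physics literature \cite{Kir}. We prove it from both sides. For the lower bound on the mixing time we correct a smooth test function near the endpoints of each long edge. For the upper bound we start from a flow that uses every pair in proportion to its probability. We then reveal the pairs in order of length and reroute the discrepancy through shorter edges. The rerouting is a martingale, so its energy can be computed. Applied in every dyadic box, the flow estimate gives a Sobolev inequality, which deals with the worst starting point.

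In the planar critical case conductivity and resistance feed back on each other. With $u=\log r$ we prove one-sided versions of the system $d\sigma/du=\pi\beta\theta^2/(4R)$, $dR/du=1/(2\pi\sigma)$. Its power-law solutions are $\sigma\asymp u^\gamma$, $R\asymp u^{1-\gamma}$.

The closest earlier work is \cite{MS,CS1,BBY}. Scaling limits on the infinite cluster are in \cite{CS2,BT,BCKW}, and escape probabilities from the endpoints of long edges already play a role in \cite{CS2}. Heat kernel bounds with logarithmic errors are in \cite{CS1,CCK}, and recurrence for $d=2$, $s=4$ is due to Berger \cite{Ber}. Homogenisation at $s=d+2$ for uniformly elliptic weights on all pairs was recently studied in \cite{BD,CGW}.

Several of our steps adapt known ideas. Theorem~\ref{thm:alloc} is a variant, with a short proof, of the allocation theorems of \cite{CS1,MS}, and its diameter bound uses hierarchies as in \cite{Bis}. The proof of Proposition~\ref{prop:poinc}(1) follows the extension method of \cite{AD} and the use of H\"older's inequality in \cite{ADS}. Lemma~\ref{lem:moll} is in the spirit of \cite{BBM}. In the diffusive regime we use the classical corrector \cite{DFGW,FHS}. For a different route from scaling limits to mixing times see \cite{CHK}.

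\medskip\noindent\textbf{Notation.}
For $e=(x,y)$ let $\nabla_ef=f(y)-f(x)$. The \emph{energy} $\cE_A(f)$ is the sum of $(\nabla_ef)^2$ over the open edges inside $A$, and $\cE=\cE_{\Z^d}$. We write $\deg(A)$ for the sum of the degrees in $A$, $B(x,r)$ for a closed Euclidean ball, and $\square_t=t\square$. Since $\Lambda_n$ depends only on $\lfloor n/2\rfloor$, we may take $n$ odd, so that $\Lambda_n=\square_n\cap\Z^d$. Constants $c,C$ change from line to line. ``W.h.p.'' means with probability tending to one.

\medskip\noindent\textbf{Organisation.}
Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:lower} constructs the test functions. Section~\ref{sec:prep} describes the giant component, and Section~\ref{sec:flow} proves the effective medium bound. Theorem~\ref{thm:planar} is proved in Section~\ref{sec:planar} and Theorem~\ref{thm:main} in Section~\ref{sec:final}. Section~\ref{sec:d1} supplies the one change needed for $d=1$, $s>2$.

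\section{Preliminary results}\label{sec:prelim}

\subsection{Tilings}
A \emph{cube} of side $L\ge1$ is a translate of $[0,L)^d$. We also regard it as the graph induced on its lattice points. For $\ell=2^{-k}L$, let $\cT_\ell(Q)$ be the partition of a cube $Q$ into \emph{tiles} of side $\ell$. ``Side about $\ell$'' means the dyadic value in $[\ell,2\ell)$. The largest cluster of $Q$ is $\cC(Q)$, and $f_Q$ is the average of $f$ over $\cC(Q)$.

An event attached to a cube of side $L$ holds \emph{with very high probability} (w.v.h.p.) if it fails with probability at most $Ce^{-L^c}$. An event is \emph{negligible} if its probability is $O(L^{-A})$ for every $A$. Put
\[
N(r)=\exp\big((\log\log r)^2\big),
\]
which grows faster than every power of $\log r$ and slower than every power of $r$. The subcubes of $Q$ have only polynomially many vertex sets. Hence, outside a negligible event, a w.v.h.p.\ property holds in all subcubes of side at least $N(L)$.

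\subsection{Auxiliary lemmas}
By the Chernoff bound, for each $\eps>0$, w.v.h.p.
\begin{equation}\label{eq:deg}
\max_{x\in Q}\deg(x)\le L^\eps,\qquad \deg(Q)\le CL^d,\qquad \#\{\text{open edges leaving }Q\}\le L^{d-c}.
\end{equation}
We use three results on percolation.

\begin{thm}\label{thm:input}
\leavevmode
\begin{enumerate}
\item \cite[Theorem 3.2]{Bis} If $s<2d$, there is $\theta_1>0$ such that $|\cC(Q)|\ge\theta_1L^d$ w.v.h.p.
\item \cite[Theorems 1.3 and 1.8]{Bau} If $d\ge2$ and $s\ge2d$, then for each $\eps>0$ we have $|\cC(Q)|\ge(\theta-\eps)L^d$ w.h.p.\ as $L\to\infty$.
\item \cite{DP,LSS} Let $d\ge2$ and $\delta>0$. Consider a $1$-dependent site percolation whose sites are open with probability close enough to one. For large $m$, a box of $m^d$ sites contains a connected set of at least $(1-\delta)m^d$ open sites, with probability at least $1-e^{-cm^{d-1}}$.
\end{enumerate}
\end{thm}

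Parts (1) and (2) are trivial in the nearest-neighbour variant. The next lemma is the source of all our estimates on long edges from the side of flows.

\begin{lem}[Rerouting]\label{lem:reroute}
Order and orient the pairs of a finite set $A$. Let $\iota_e$ and $r_e$ be determined by the states of the pairs before $e$. Whenever $\iota_e\neq0$, assume that $r_e$ is at least the effective resistance between the endpoints of $e$ in the graph of open pairs before $e$. Suppose that $\sum_e\bp_e\iota_e^2(1+r_e)\le V$ for a constant $V$. Then there is a random variable $Y\ge0$ such that, for all $f$,
\[
\Big|\sum_e\bp_e\iota_e\nabla_ef\Big|\le\Big(Y+\max_{\iota_e\ne0}\bp_e^{1/2}\Big)\big(V\cE_A(f)\big)^{1/2}.
\]
We have $\bE Y^2\le1$, also conditionally on any initial segment of pairs on which $\iota$ vanishes identically. If moreover $\iota_e^2(1+r_e)\le CV$ for all $e$, then $\bP(Y>y)\le Ce^{-cy}$.
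\end{lem}

\begin{proof}
Let $\one_e$ be the unit flow along $e$. Let $\vartheta_e$ be the unit current between the same endpoints in the graph of earlier open pairs. Then $\one_e-\vartheta_e$ is orthogonal to all gradients and has squared norm at most $1+r_e$. The sum
\[
M=\sum_e(\omega_e-\bp_e)\iota_e(\one_e-\vartheta_e)
\]
is the final value of a Hilbert-space martingale with predictable variation at most $V$. The flow
\[
\Theta=M+\sum_e\bp_e\iota_e\one_e=\sum_e\omega_e\iota_e\one_e-\sum_e(\omega_e-\bp_e)\iota_e\vartheta_e
\]
is supported on open edges. Therefore $|\sum_e\bp_e\iota_e\nabla_ef|=|\langle\Theta,\nabla f\rangle|\le\|\Theta\|\cE_A(f)^{1/2}$. Take $Y=\|M\|/V^{1/2}$. The tail bound is Bennett's inequality in Hilbert space \cite[Theorem 3.4]{Pin}: if the increments have norm at most $a$ and the predictable variation is at most $a^2$, then $\bP(\|M\|\ge ya)\le2e^{y-(1+y)\log(1+y)}$.
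\end{proof}

\section{The lower bound: test functions}\label{sec:lower}

Let $\bar\Sigma_n$ be $n^{d-\alpha}$ in the stable regime, $n^{d-2}$ in the diffusive regime, and $n^{d-2}\log n$ in the critical regime with $d\ge3$. In the planar critical case let $\bar\Sigma_n=\sigma(n)+(\log\log n)^2$. Corollary~\ref{cor:basic} and Theorem~\ref{thm:planar} will show that $\bar\Sigma_n\le C\Sigma_n$.

\begin{prop}\label{prop:test}
Let $u\in C_c^\infty(\R^d)$ and $\eps>0$. There are random functions $f_n$ on $\Lambda_n$ such that $n^{-d}\sum_x\deg(x)(f_n(x)-u(x/n))^2\to0$ in probability and, for large $n$,
\[
\bE\,\cE_{\Lambda_n\cap\cC_\infty}(f_n)\le\Sigma_n\cA(u)+\eps\bar\Sigma_n .
\]
\end{prop}

\subsection{Local corrections}
Fix $1\le\rho\le r$ and call the open edges of length at most $r$ \emph{old}. Let $\psi_x$ minimise the energy on old edges among functions equal to $1$ at $x$ and to $0$ outside $B(x,\rho)$. We take $\psi_x=0$ off the old cluster of $x$, so that $0\le\psi_x\le1$. Let $C_x$ be its energy.

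For a pair $e=(x,y)$ longer than $3r$ put $\psi_e=t\psi_x-t'\psi_y$, where $t,t'\ge0$ minimise
\[
(1-t-t')^2+t^2C_x+t'^2C_y .
\]
We take $t=t'=\frac12$ if $C_x=C_y=0$. The minimum is $(1+1/C_x+1/C_y)^{-1}$. The variables $C_x,C_y$ are independent, and each is stochastically at most $1/R_\rho$. So the minimum has mean at most $\kappa_e:=\kappa(\rho)$. For a pair of length in $(r,3r]$ put $t=t'=0$ and $\kappa_e=1$.

\begin{lem}\label{lem:local}
Let $\cN$ be a set of pairs longer than $r$ in a finite set $A$, let $(a_e)$ be real numbers, and let $f$ be determined by the old edges. Put $\Delta_e^2=\bE(\nabla_ef-a_e)^2$ and
\[
f'=f+\sum_{e\in\cN}(\omega_e-\bp_e)a_e\psi_e .
\]
The expected energy of $f'$ on the old edges of $A$ and the open edges of $\cN$ exceeds the expected energy of $f$ on the old edges of $A$ by at most
\[
\sum_{e\in\cN}\bp_e\Big[(\kappa_e+C\rho^dr^{-\alpha})a_e^2+C|a_e|\Delta_e+C\Delta_e^2\Big].
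\]
Also, $\bE(f'(x)-f(x))^2$ is at most the sum of $\bp_ea_e^2$ over the $e\in\cN$ with an endpoint in $B(x,\rho)$.
\end{lem}

\begin{proof}
Condition on the old edges, so that the summands of $f'-f$ are independent and centred. This gives the last claim. Put $v_{e'}=\sum_e\bp_ea_e^2(\nabla_{e'}\psi_e)^2$. An old edge $e'$ contributes at most $(\nabla_{e'}f)^2+v_{e'}$. A pair $e'\in\cN$ contributes at most
\[
\bp_{e'}\Big[\big(\nabla_{e'}f-(1-\bp_{e'})(t+t')a_{e'}\big)^2+v_{e'}\Big].
\]
Now sum over $e'$. The old energy of $\psi_e$ is at most $t^2C_x+t'^2C_y$, because no old edge joins the two supports. Finally $\sum_{e'\in\cN}\bp_{e'}(\nabla_{e'}\psi_e)^2\le C\rho^dr^{-\alpha}$ and $\bp_e\le Cr^{-\alpha}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:test}, stable and critical regimes with $s<2d$]
Let $f=u(\cdot/n)$ and $a_e=\nabla_ef$, let $\cN$ consist of all pairs in $\Lambda_n$ longer than $r$, and take $f_n=f'$. For fixed $r$,
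\[
\sum_{e\in\cN}\bp_ea_e^2=(c'\cA(u)+o(1))\bar\Sigma_n,\qquad \Sigma_n=(c'\kappa+o(1))\bar\Sigma_n .
\]
Here $c'=\beta$ in the stable regime, by Riemann sums, and $c'=\beta|\mathbb S^{d-1}|/(2d)$ in the critical regime, by Taylor's formula. The sum of $\bp_e(\nabla_ef)^2$ over pairs of length at most $3r$ is $O(n^{d-2})=o(\bar\Sigma_n)$. Choosing first $\rho$ and then $r$ large gives the energy bound. Also $\bE\sum_x(f'(x)-f(x))^2=O(\bar\Sigma_n)=O(n^{d-c})$, which suffices by \eqref{eq:deg}.
\end{proof}

\subsection{The planar corrector}
Let $d=2$ and $s=4$. Now the correction has to be iterated.

\begin{lem}\label{lem:corrector}
Let $\delta>0$. For every $r\ge3$ there is a stationary field $\chi=\chi_r:\Z^2\to\R^2$, equivariant under the lattice symmetries, such that:
\begin{enumerate}
\item $\chi(x)$ is determined by the edges of length at most $r$ inside $B(x,3r)$;
\item $|\chi|\le r\log^2r$ and $\bE|\chi(0)|^2\le r^2$;
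\item with $W_z=z+\chi(z)-\chi(0)$, we have
\[
\tfrac14\textstyle\sum_{|z|\le r}\bE\big[\omega_{0z}|W_z|^2\big]\le\bar\sigma(r):=(1+\delta)\sigma(r)+C_\delta\log\log r.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $r$ below a large threshold take $\chi=0$. Given $\chi_r$, we construct $\chi_{r'}$ for $r'=r^{1+\delta}$. Take $\rho=r^{1-\delta}$, let $\cN$ be the set of pairs with length in $(r,r']$, and put
\[
\chi'=\chi_r+\sum_{e=(x,y)\in\cN}(\omega_e-\bp_e)(y-x)\psi_e .
\]
This field satisfies (1) at scale $r'$, and $\bE|\chi'(0)|^2\le r^2+C\rho^2\log r'\le r'^2$. Apply Lemma~\ref{lem:local} to each coordinate of $x+\chi_r(x)$, with $\Delta_e\le2r$, in a large box, and divide by the volume. The left side of (3) increases by at most
\[
(1+\delta)\tfrac{\pi\beta}2\,\kappa(\rho)\log(r'/r)+C .
\]

We have $|\chi'(x)|\le r\log^2r+r'(\nu_x+1)$, where $\nu_x$ counts the open edges of $\cN$ with an endpoint in $B(x,\rho)$. Since $\bE\nu_x\le1$, we have $\bP(\nu_x\ge m)\le1/m!$. So the event $|\chi'(x)|>r'\log^2r'$ is superpolynomially unlikely, while all moments involved are polynomial in $r'$. Let $\chi_{r'}(x)=0$ on this event and $\chi_{r'}(x)=\chi'(x)$ otherwise. This changes the left side of (3) by $o(1)$.

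A given scale $r$ is reached in $O(\log\log r)$ steps. As $\kappa(\cdot)$ is non-increasing, the terms $\kappa(\rho)\log(r'/r)$ of these steps add up to at most
\[
\int_1^r\kappa\big(t^{\frac{1-\delta}{1+\delta}}\big)\frac{dt}t\le\frac{1+\delta}{1-\delta}\int_1^r\kappa(t)\frac{dt}t .
\]
Renaming $\delta$ gives (3).
\end{proof}

\begin{lem}\label{lem:compose}
Let $v$ be Lipschitz, let $U$ be uniform on $\square$ and independent of $\omega$, and let $g(x)=v(x+\chi_r(x)+U)$. Let $D$ be a convex set containing the $(r\log^2r+1)$-neighbourhood of $A\subset\Z^2$. For $r'\ge r$, the expected energy of $g$ on the edges in $A$ of length at most $r'$ is at most
\[
\big(\bar\sigma(r)+C\log(2r'/r)\big)\int_D|\nabla v|^2 .
\]
\end{lem}

\begin{proof}
By stationarity, summing over $x$ and averaging over $U$ produces an integral over $\R^2$. So the expected energy is at most
\[
\frac12\sum_{|z|\le r'}\bE\Big[\omega_{0z}\int_{D\cap(D-W_z)}\big(v(y+W_z)-v(y)\big)^2dy\Big]\le\frac12\sum_{|z|\le r'}\bE\Big[\omega_{0z}\int_D(W_z\cdot\nabla v)^2\Big].
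\]
By symmetry the matrix $\sum_{|z|\le r}\bE[\omega_{0z}W_z\otimes W_z]$ is scalar, so (3) bounds the terms with $|z|\le r$. For $|z|>r$ the variable $\omega_{0z}$ is independent of $W_z$, and $\bE|W_z|^2\le C|z|^2$.
\end{proof}

Proposition~\ref{prop:test} in the planar critical case follows by taking $v=u(\cdot/n)$, $r=n/\log^3n$, $r'=2n$, $A=\Lambda_n$ and $D=\square_{(1+o(1))n}$.

\subsection{The diffusive regime}\label{sec:diff}
Let $d\ge2$ and $s>d+2$. Consider stationary antisymmetric fields $\Psi(x,y)$ on the open edges of $\cC_\infty$, extended by zero, with the scalar product $\frac12\sum_z\bE[\Psi(0,z)\Psi'(0,z)]$. The coordinate field $z_i$ has finite norm. Let $\Psi_i$ be its projection on the orthogonal complement of the gradients of bounded stationary functions. Put $\sigma=\|\Psi_1\|^2$ and $\Psi=(\Psi_1,\dots,\Psi_d)$. Orthogonality and lattice symmetry give the following two properties, which are all that we use.
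\begin{itemize}
\item[(D1)] $\sum_y\Psi(x,y)=0$ for all $x$, and $\langle\Psi_i,\Psi_k\rangle=\frac12\sum_z\bE[z_k\Psi_i(0,z)]=\sigma\delta_{ik}$, the last sum and expectation converging absolutely.
\item[(D2)] There are fields $\chi:\Z^d\to\R^d$ with stationary increments and $\max_{\Lambda_n}|\chi|=o(n)$ a.s., for which the gradient of $x+\chi(x)$ is as close to $\Psi$ in norm as we wish.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:test}, diffusive regime]
Take $f_n(x)=u((x+\chi(x))/n)$. For $e=(x,x+z)$ with $z$ fixed, $n\nabla_ef_n=(\nabla u(x/n)+o(1))\cdot(z+\nabla_e\chi)$. In all cases $n|\nabla_ef_n|\le C|z+\nabla_e\chi|$. By dominated convergence, $n^{2-d}\bE\,\cE_{\Lambda_n\cap\cC_\infty}(f_n)\to\int_\square\nabla u\cdot S\nabla u$, for a matrix $S$ that is as close to $\sigma\,\mathrm{Id}$ as we wish.
\end{proof}

\section{Preparation for the upper bound}\label{sec:prep}

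\subsection{The allocation theorem}

\begin{thm}\label{thm:alloc}
There are $\theta_0,c>0$ such that, for every $\eps>0$, the following hold w.v.h.p.\ for a cube $Q$ of side $L$.
\begin{enumerate}
\item $|\cC(Q)|\ge\theta_0L^d$, and all other clusters of $Q$ have at most $L^\eps$ vertices. If $s<2d$, the graph diameter of $\cC(Q)$ is at most $L^\eps$.
\item For each tile side $\ell\ge L^\eps$, the cluster $\cC(Q)$ can be partitioned into connected sets $D_q\supseteq\cC(q)$, $q\in\cT_\ell(Q)$, with $\deg(D_q\setminus\cC(q))\le\ell^{d-c}$ and $\deg(D_q)\le C\ell^d$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: the core.} Fix a small $\eta>0$ and tile $Q$ by cubes $b$ of side $\ell_1$ about $L^\eta$. We choose sets $\cK(b)\subseteq b$, determined by the edges inside $b$, with the following properties w.v.h.p. Each $\cK(b)$ has at least $\theta_0\ell_1^d$ vertices and lies in one cluster of $b$, and $\cK=\bigcup_b\cK(b)$ lies in one cluster of $Q$.

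If $s<2d$, take $\cK(b)=\cC(b)$ and use Theorem~\ref{thm:input}(1). Fix $\delta>0$ with $(1+\delta)s<2d$. Choose a bounded number of tile sides $\ell_1<\ell_2<\dots<\ell_m=L$ with $\ell_{i+1}\le\ell_i^{1+\delta}$. Take two $\ell_i$-tiles in the same $\ell_{i+1}$-tile. Their parts of $\cK$ are joined by an edge except with probability $\exp(-c\ell_i^{2d}\ell_{i+1}^{-s})$. So at each step the diameter at most doubles and increases by one. Any two vertices of $\cK$ are therefore within graph distance $C\ell_1^d$.

If $s\ge2d$, take $\cK(b)=b$ in the nearest-neighbour variant. Otherwise $d\ge2$. Divide $\Z^d$ into blocks of side $K$. Call a site $v\in\Z^d$ open if the largest clusters of the $2^d$ blocks of $P_v=Kv+[0,2K)^d$ each have at least $\theta K^d/2$ vertices and are connected to each other in $P_v$. This process is $1$-dependent. By Theorem~\ref{thm:input}(2) and the ergodic theorem, w.h.p.\ the largest clusters of $P_v$ and of its blocks agree with the trace of $\cC_\infty$ up to $o(K^d)$ vertices. Hence $v$ is open with probability tending to one as $K\to\infty$. Fix $K$ so that Theorem~\ref{thm:input}(3) applies with $\delta=4^{-d}$. Take a largest connected set of open sites with $P_v\subseteq b$, and let $\cK(b)$ be the union of the largest clusters of their blocks. Two adjacent tiles lie in a subcube of $Q$ of side $2\ell_1$. Both of their site sets meet the dense site set of this subcube, so $\cK$ lies in one cluster.

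\emph{Step 2: the other vertices.} Reveal the graph induced on $Q\setminus\cK$. By \eqref{eq:deg} all degrees are at most $\ell_1$. Put $h=\lceil\ell_1^{s+1}\rceil$. Split every component with at least $h$ vertices into connected pieces with between $h$ and $(\ell_1+1)h$ vertices. To do this, repeatedly cut off from a rooted spanning tree a minimal subtree of descendants with at least $h$ vertices, and merge the remainder with an adjacent piece.

Each vertex outside $\cK$ has an unrevealed pair to $\cK$ that is open with probability at least $c\ell_1^{-s}$. So w.v.h.p.\ every piece has an edge to $\cK$. Each smaller component either has an edge to $\cK$ or is a cluster of $Q$. Assign each piece, and each smaller component of the first kind, to one of its neighbours in $\cK$. This partitions the cluster of $\cK$ into connected \emph{cells} of size at most $\ell_1^{s+4}$, each containing one vertex of $\cK$. Taking $\eta$ small proves (1).

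\emph{Step 3: proof of (2).} Take $\eta$ much smaller than $\eps$. By (1), applied in the tiles $q$ and in $Q$, we have $\cK\subseteq\bigcup_q\cC(q)\subseteq\cC(Q)$. From $x\in\cC(Q)$, follow a fixed spanning tree of its cell towards $\cK$. Put $x\in D_q$ if the first vertex of $\bigcup_q\cC(q)$ on this path lies in $q$. The set $D_q\setminus\cC(q)$ consists of parts of cells. Each part is attached to $\cC(q)$ by an open edge, which must leave $q$. By \eqref{eq:deg}, $\deg(D_q\setminus\cC(q))\le\ell^{d-c}\ell_1^{s+5}$, and (2) follows with a smaller $c$.
\end{proof}

In a connected graph on $m$ vertices, $(f(x)-f(y))^2$ is at most $m$ times the energy. Hence
\begin{equation}\label{eq:crude}
(f(x)-f(y))^2\le C\ell^d\,\cE_{D_q}(f)\qquad(x,y\in D_q).
\end{equation}

\subsection{Poincar\'e inequalities}
Let $\lambda(Q)$ be the best constant in $\sum_{x\in\cC(Q)}(f(x)-f_Q)^2\le\lambda(Q)\cE_Q(f)$.

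\begin{prop}\label{prop:poinc}
W.v.h.p.\ {\rm(1)} $\lambda(Q)\le CL^2$, and {\rm(2)} $\lambda(Q)\le L^{d-c}$ if $s<2d$.
\end{prop}

\begin{proof}
(1) Call a cube of side $t$ \emph{good} if its largest cluster has at least $\theta_0t^d$ vertices and all others have fewer than $\theta_0(t/2)^d$. If $q\subseteq q'$ and all cubes between them are good, then $\cC(q)\subseteq\cC(q')$.

Let $w(x)$ be one plus the supremum of the sides of the bad subcubes of $Q$ containing $x$. It has stretched exponential tails. W.v.h.p.\ no bad subcube has side above $L^\eps$. If we ignore such cubes, the $w(x)$ are bounded by $L^\eps+1$ and are $2L^\eps$-dependent. Split them into independent families and apply Hoeffding's inequality, with $\eps$ small. This gives $\sum_xw(x)^A\le C_AL^d$ w.v.h.p., for each $A$.

Let $\tilde f(x)$ be the value of $f$ at a fixed vertex of $\cC(q_x)$, where $q_x\ni x$ is a subcube of side $w(x)$. For a lattice bond $e=(x,y)$, the cubes $q_x$ and $q_y$ lie in a subcube $q_e$ of side $t_e=w(x)+w(y)+1$. Both chosen vertices lie in $\cC(q_e)$, so $(\nabla_e\tilde f)^2\le Ct_e^d\cE_{q_e}(f)$. A given edge lies in $q_e$ only if it is within distance $Ct_e$ of $e$. Hence $\sum_et_e^{-d-1}\cE_{q_e}(f)\le C\cE_Q(f)$. With $p=\max(1,2d/(d+2))<2$, H\"older's inequality gives
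\[
\sum_e|\nabla_e\tilde f|^p\le C\Big(\sum_et_e^{(2d+1)p/(2-p)}\Big)^{1-p/2}\cE_Q(f)^{p/2}\le CL^{d(1-p/2)}\cE_Q(f)^{p/2}.
\]
By the Sobolev--Poincar\'e inequality in a lattice box, $\sum_{x\in Q}(\tilde f(x)-a)^2\le CL^2\cE_Q(f)$ for some $a\in\R$.

Now tile $Q$ with side $\ell$ about $L^{1/(2d)}$. For $x$ in a tile $q$, both $\cC(q_x)$ and $\cC(q)$ lie in the largest cluster of a subcube of side $3\ell$ around $q$. So $\sum_q\sum_{x\in q}(\tilde f(x)-f_q)^2\le C\ell^{2d}\cE_Q(f)$, and therefore $\sum_q\ell^d(f_q-a)^2\le CL^2\cE_Q(f)$. Conclude with Theorem~\ref{thm:alloc}(2) and \eqref{eq:crude}.

(2) Tile $Q$ with side $\ell$ about $L^{1-\delta}$, where $2d(1-\delta)>s$. Let $q,q'$ be tiles that do not touch, and order the pairs so that those between $q$ and $q'$ come last. W.v.h.p.\ $\cC(q)$ and $\cC(q')$ both have an edge to the largest cluster of a third tile. By Theorem~\ref{thm:alloc}(1), the resistance between their vertices in the earlier graph is then at most $CL^\eps$. On this event, apply Lemma~\ref{lem:reroute} with $\bp_e\iota_e=1/(|\cC(q)||\cC(q')|)$ on $\cC(q)\times\cC(q')$ and $V=CL^{s+\eps}\ell^{-2d}$. W.v.h.p.
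\[
(f_q-f_{q'})^2\le CL^{s+2\eps}\ell^{-2d}\cE_Q(f).
\]
The same follows for touching tiles by passing through a third one.

The diameter bound gives $\sum_{x\in\cC(q)}(f(x)-f_q)^2\le C\ell^dL^\eps\cE_q(f)$. At most $L^d\ell^{-c}$ vertices of $\cC(Q)$ lie in no $\cC(q)$, and each of them satisfies $(f(x)-f_q)^2\le L^\eps\cE_Q(f)$ for all $q$. Altogether $\lambda(Q)\le CL^{d+2\eps}(L^s\ell^{-2d}+(\ell/L)^d+\ell^{-c})$. Take $\eps$ small.
\end{proof}

Call a cube \emph{regular} if it is good and satisfies the bounds of Proposition~\ref{prop:poinc}. Let $q\subseteq Q$ have sides $\ell$ and $L$, and suppose that all cubes between them are regular. Doubling the side repeatedly gives $\cC(q)\subseteq\cC(Q)$ and
\begin{equation}\label{eq:chain}
|f_q-f_Q|\le C\cE_Q(f)^{1/2}\times\begin{cases}\ell^{-c}&\text{if }s<2d,\\ \log(2L/\ell)&\text{if }d=2.\end{cases}
\end{equation}
For any disjoint family of such cubes $q$ of side $\ell$, Jensen's inequality gives
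\begin{equation}\label{eq:coarse}
\sum_q\ell^d(f_q-f_Q)^2\le CL^2\cE_Q(f).
\end{equation}

Let $\cG_K=\{0\in\cC(\square_K)\}$, and let $\cG'_K$ be the event that all cubes of side at least $K$ containing $0$ are regular. Then $\bP(\cG_K')\to1$. On $\cG_K'$ the clusters $\cC(\square_t)$, $t\ge K$, increase to $\cC_\infty$, so $\bP(\cG_K)\to\theta$. Suppose that $d=2$, that $\cG_K\cap\cG_K'$ holds, and that $f$ vanishes outside $B(0,r)$. Then, for $t,r\ge K$,
\begin{equation}\label{eq:ends}
|f(0)-f_{\square_t}|\le C_K\log t\;\cE(f)^{1/2},\qquad |f_{\square_r}|\le C\cE(f)^{1/2}.
\end{equation}
The first bound is \eqref{eq:chain}. The second follows from the Poincar\'e inequality in $\square_{Cr}$, since $f$ vanishes on half of $\cC(\square_{Cr})$.

\begin{cor}\label{cor:basic}
{\rm(1)} W.h.p.\ $\cC_n\subseteq\cC_\infty$ and $|(\Lambda_n\cap\cC_\infty)\setminus\cC_n|\le n^{d-c}$. In probability, the total degree of the graph $\cC_n$ is $(\mathsf m+o(1))n^d$, and $\pi_n(nq)\to|q|$ for every box $q\subseteq\square$.

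{\rm(2)} If $s<2d$ then $\kappa>0$. In the diffusive regime $\sigma>0$. If $d=2$, then $R_r\le C\log^2r$ for $r\ge2$ with probability bounded away from zero.
\end{cor}

\begin{proof}
(1) The expected number of vertices of $\Lambda_n$ in finite clusters of size at least $\theta_0n^d$ is $o(n^d)$, so $\cC_n\subseteq\cC_\infty$ w.h.p. Every other vertex of $\Lambda_n\cap\cC_\infty$ lies in a cluster of $\Lambda_n$ that has at most $n^\eps$ vertices and an edge leaving the box. Use \eqref{eq:deg} and the ergodic theorem.

(2) If $s<2d$, then on $\cG_K\cap\cG_K'$ the bound \eqref{eq:chain} gives $|f(0)|\le C_K\cE(f)^{1/2}$ for finitely supported $f$. So $\sup_rR_r<\infty$ with positive probability. The claim for $d=2$ follows from \eqref{eq:ends}. In the diffusive regime apply Proposition~\ref{prop:test} with $u(x)=x_1$ on $\square$. Proposition~\ref{prop:poinc}(1) gives $\cE_{\cC_n}(f_n)\ge cn^{d-2}$ w.h.p., so $\sigma+\eps\ge c$ for all $\eps>0$.
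\end{proof}

\section{The effective medium bound}\label{sec:flow}

In this section the regime is stable or critical. For $r\ge e$ let $T(r)=\max\{1,(\log\log r)^5\}$ and
\[
\kappa_*(r)=\begin{cases}\kappa&\text{if }s<2d,\\ \bE\big[(T(r)+R_r+R_r')^{-1}\big]&\text{if }d=2,\ s=4,\end{cases}\qquad k(z)=\beta\kappa_*(|z|)\,|z|^{-s}.
\]
The function $\kappa_*$ is non-increasing, and $\kappa_*(r)\ge c/\log^2r$ by Corollary~\ref{cor:basic}. A \emph{coarse-graining} of $f$ in a cube $Q$ of side $L$ is the step function $F$ equal to $f_q$ on each $q\in\cT_{\ell_0}(Q)$, for a fixed tile side $\ell_0\in[N(L),N(L)^2]$.

\begin{prop}\label{prop:emb}
Fix $\tau\in(0,1)$. Let $j$ be a deterministic bounded antisymmetric function on $Q^2$ that vanishes when $|x-y|<r_-:=\exp((\log L)^\tau)$. Let $V\ge\frac12\iint k(x-y)j(x,y)^2\,dx\,dy$. There is a random variable $Z\ge0$ such that, outside a negligible event, for all $f$,
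\[
\Big(\frac12\iint k(x-y)\,j(x,y)\,\big(F(y)-F(x)\big)\,dx\,dy\Big)^2\le Z\,V\,\cE_Q(f).
\]
We have $\bE Z\le1+o(1)$, also conditionally on the edges of length at most $\log L$. If $\sup j^2\le V$, then $\bP(Z>m)\le Ce^{-c\sqrt m}$. All estimates are uniform in $j$.
\end{prop}

\subsection{Free and wired resistances}
Flows need resistances inside a box, whereas $\kappa(r)$ is defined through the resistance to the outside of a ball. We first compare the two. For a cube $b$ and $x\in b$ put
\[
\cR_b(x)=\sup_f\frac{(f(x)-f_b)^2}{\cE_b(f)},
\]
which is infinite if $x\notin\cC(b)$. Let $R_r(x)$ be the resistance from $x$ to the complement of $B(x,r)$. Let $\xi(r)=r^{-c}$ if $s<2d$, and $\xi(r)=(\log\log r)^2$ in the planar critical case.

\begin{lem}\label{lem:wired}
Let $r$ be large and $N=N(r)$. Let $b$ have side $t\in[r^{\alpha/4},r/\sqrt d]$, and let $X$ be a uniform vertex of $b$, independent of $\omega$. With probability at least $1-CN^{-1/2}$,
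\[
\cR_b(X)^{1/2}\le(1+CN^{-1/4})R_r(X)^{1/2}+C\xi(r).
\]
\end{lem}

\begin{proof}
We work on the w.v.h.p.\ events of Section~\ref{sec:prep}. At most $t^{d-c}$ vertices of $b\setminus\cC(b)$ are connected to the outside of $b$, and the others have $R_r(x)=\infty$. So let $x\in\cC(b)$.

Put $\mu=N^4t^{-\alpha}$, and tile $b$ with side $t'$ about $t^{\alpha/2}/N^3$. Apply Theorem~\ref{thm:alloc}(2) with a tile side about $t'^{1/(2d)}$. For $y\in D_{q'}$ let $\hat f(y)=f_q$, where $q$ is the $t'$-tile containing $q'$. By \eqref{eq:crude} and \eqref{eq:coarse}, $\|f-\hat f\|_2^2\le Ct'^2\cE_b(f)$ for the counting measure on $\cC(b)$. By \eqref{eq:chain}, $|\hat f-f_b|\le C\xi(r)\cE_b(f)^{1/2}$.

Consider the walk on $\cC(b)$ that crosses each open edge at rate one and is killed at rate $\mu$. Let $g$ be its Green function with pole $x$. Then $\mu g$ is a probability vector, and $f(x)=\cE_b(g,f)+\mu\langle g,f\rangle$ for all $f$. In particular $\cE_b(g)+\mu\|g\|_2^2=g(x)$. Hence
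\[
|f(x)-f_b|\le|\cE_b(g,f)|+\mu\|g\|_2\|f-\hat f\|_2+\max|\hat f-f_b|\le\big((1+C/N)g(x)^{1/2}+C\xi(r)\big)\cE_b(f)^{1/2}.
\]

Couple this walk with the corresponding walk on $\Z^d$ until the latter exits $b$. Let $h(x)$ be the probability that the exit occurs before the killing. Since $\max g=g(x)$, we have $g(x)\le R_r(x)+h(x)g(x)$. The function $h$ minimises $\cE(h)+\mu\sum_bh^2$ among functions equal to $1$ off $b$. Compare it with $(1-N\dist(\cdot,b^c)/t)_+$, whose expected energy is at most $Ct^d(N/t)^\alpha\log t$. This gives
\[
\bE\,h(X)^2\le C/N+C\mu^{-1}(N/t)^\alpha\log t\le C/N .
\]
So $h(X)\le N^{-1/4}$ with probability at least $1-CN^{-1/2}$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:emb}}
Outside a negligible event all subcubes of $Q$ of side at least $N(L)$ are regular.

\emph{Step 1: blocks.} Put $\ell(r)=r^{\alpha/2}/N(r)$. Consider products $q\times q'$ of two tiles of equal side $\ell$, with $r=\dist(q,q')\ge r_-/2$ and $\ell\le\ell(r)$. A \emph{block} is a maximal such product that meets $\{|x-y|\ge r_-\}$. The blocks are disjoint and cover the support of $j$, and their sides satisfy $\ell\asymp\ell(r)$. We identify $q\times q'$ with $q'\times q$.

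For a lattice pair $e=(x,y)$ in a block, let $r_e$ be the resistance from $x$ to $y$ in the graph of open edges of $Q$ of length at most $r/2$. Put $w_e=1/(1+r_e)$ if $x\in\cC(q)$ and $y\in\cC(q')$, and $w_e=0$ otherwise.

\emph{Step 2: the conductance of a block.} We claim that there is a deterministic $\eps_L\to0$ such that, outside a negligible event, every block satisfies
\begin{equation}\label{eq:block}
\Big(\min_{e\in q\times q'}\bp_e\Big)\sum_{e\in q\times q'}w_e\ge(1-\eps_L)\iint_{q\times q'}k .
\end{equation}
Write $N=N(r)$ and tile $q$ and $q'$ with side about $\ell/N$. Let $b\ni x$ and $b'\ni y$ be two of these tiles. Use \eqref{eq:chain} to pass from $b$ and $b'$ to cubes of side $r/(4\sqrt d)$, and join these by boundedly many overlapping cubes. This bounds $|f_b-f_{b'}|$ by $C\xi(r)$ times the square root of the energy on edges of length at most $r/2$. As $b$ and $b'$ are disjoint,
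\[
w_e\ge\hat w_e:=\Big(1+\big((\cR_b(x)+\cR_{b'}(y))^{1/2}+C\xi(r)\big)^2\Big)^{-1}.
\]
The tiles are independent. By Lemma~\ref{lem:wired}, the average of $\hat w_e$ over the block has mean at least $(1-o(1))\kappa_*(r)-CN^{-1/2}$. Here we use $\xi(r)\to0$ if $s<2d$, and $\xi(r)^2=o(T(r))$ in the plane.

Each tile changes the average by at most $CN^{-d}$. By the bounded differences inequality, the average falls more than $N^{-1/4}$ below its mean with probability at most $\exp(-cN^{1/2})$. This is negligible because $r\ge r_-/2$. Finally $N^{-1/4}=o(\kappa_*(r))$, and on the block $\bp_e=(1+o(1))\beta r^{-s}$ and $k\le\beta\kappa_*(r)r^{-s}$. This proves the claim.

\emph{Step 3: the flow.} Let $I=\iint_{q\times q'}kj$. If the block satisfies \eqref{eq:block}, define $\iota_e$ on it by
\[
\bp_e\iota_e=I\,w_e\Big/\sum_{e'\in q\times q'}w_{e'} .
\]
Put $\iota_e=0$ in all other cases. Order the pairs by length. Then $\iota_e$ and $r_e$ are determined by earlier pairs. By \eqref{eq:block} and the Cauchy--Schwarz inequality,
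\[
\sum_{e\in q\times q'}\bp_e\iota_e^2(1+r_e)\le\frac{I^2}{(1-\eps_L)\iint_{q\times q'}k}\le\frac1{1-\eps_L}\iint_{q\times q'}kj^2,\qquad|\iota_e|\le2w_e\sup|j| .
\]
So Lemma~\ref{lem:reroute} applies with $V/(1-\eps_L)$ and bounds $\sum_e\bp_e\iota_e\nabla_ef$.

It remains to compare this sum with $\frac12\iint kj\,(F(y)-F(x))$. We compare both with $\sum I(f_{q'}-f_q)$, summed over the blocks. By Cauchy--Schwarz and $\sum_e\bp_e\iota_e^2\le2V$, the first difference is at most $CV^{1/2}$ times the square root of
\[
\sum_{\text{blocks}}\ \sum_{x\in\cC(q),\,y\in\cC(q')}\bp_{xy}\big[(f(x)-f_q)^2+(f(y)-f_{q'})^2\big].
\]
In blocks of side $\ell$ we have $r^{-\alpha}\le(\ell N(r_-/2))^{-2}$, so for fixed $x$ the $\bp_{xy}$ add up to at most $C(\ell N(r_-/2))^{-2}$. Since $\lambda(q)\le C\ell^2$ and there are $O(\log L)$ sides, the display is at most $C\log L\cdot N(r_-/2)^{-2}\cE_Q(f)=o(1)\cE_Q(f)$. The second difference is bounded in the same way, using $\int_q(F-f_q)^2\le C\ell^2\cE_q(f)$ from \eqref{eq:coarse}. The proposition follows with $Z^{1/2}=(1+o(1))Y+o(1)$.\qed

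\medskip
In the critical regime we use the following choice of $j$. We write $\nabla^*J=-\operatorname{div}J$.

\begin{lem}\label{lem:moll}
Let $J$ be a compactly supported Lipschitz vector field and $e\le r_1<r_2$. Put
\[
j(x,y)=\tfrac12\big(J(x)+J(y)\big)\cdot(y-x)\,\one_{\{r_1<|x-y|<r_2\}},\qquad \varsigma=\frac1{2d}\int_{r_1<|z|<r_2}k(z)|z|^2dz .
\]
There is a radial probability density $\varphi$ supported in $B(0,r_2)$ such that, for all bounded $F$,
\[
\frac12\iint kj\,\big(F(y)-F(x)\big)=\varsigma\int(\nabla^*J)\,(F*\varphi),\qquad\frac12\iint kj^2\le\varsigma\int|J|^2 .
\]
\end{lem}

\begin{proof}
Let $k_0$ be $k$ restricted to the annulus, and let $\varphi(z)=(2\varsigma)^{-1}\int_{|z|}^\infty k_0(t)t\,dt$. By Fubini's theorem $\int\varphi=1$. Moreover $2\varsigma\nabla(F*\varphi)(x)=\int k_0(z)z\,(F(x+z)-F(x))\,dz$. The identity follows by symmetry in $x$ and $y$. The inequality follows from convexity and $\int k_0(z)(v\cdot z)^2dz=2\varsigma|v|^2$.
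\end{proof}

\section{The planar critical case}\label{sec:planar}

Here $d=2$, $s=4$ and $u=\log r$. Note that $\gamma/(1-\gamma)=\pi^2\beta\theta^2/2$. Both bounds below are proved by induction on the scale, with a constant $\mathsf B\ge1$. The inductive step works for $r\ge r_*$, where $r_*$ does not depend on $\mathsf B$. We then choose $\mathsf B$ so large that the claim holds for $r\le r_*$.

\begin{prop}\label{prop:up}
For $\gamma<\gamma'<1$ and $r\ge2$ we have $\kappa(r)\le Cu^{\gamma'-1}$ and $\bE[1/R_r]\le Cu^{\gamma'-1}$.
\end{prop}

\begin{proof}
Assume $\kappa(t)\le\mathsf B(\log t)^{\gamma'-1}$ for $1<t\le r/2$. Then $\sigma(t)\le\frac{\pi\beta\mathsf B}{2\gamma'}(\log t)^{\gamma'}$ in this range. Fix a small $\eps>0$, and then $\delta$ small and $a,K$ large in terms of $\eps$.

For integers $\sqrt u\le i\le u/a-1$ let $\rho_i=e^{ia}$. Let $v_i(y)$ equal $1$ for $|y|\le2\rho_i$, vanish for $|y|\ge\rho_{i+1}/2$, and be affine in $\log|y|$ in between. Then $\int|\nabla v_i|^2=2\pi/(a-\log4)$. Let $g_i$ be the function that Lemma~\ref{lem:compose} builds from $v_i$ and the corrector at scale $\rho_i/\log^3\rho_i$. It equals $1$ on $B(0,1.5\rho_i)$ and $0$ outside $B(0,0.6\rho_{i+1})$. Put $\psi=\sum_ic_ig_i$, where $c_i\propto i^{-\gamma'}$ and $\sum_ic_i=1$. Let $E$ be the event that the cluster of $0$ leaves $B(0,K)$. Then $1/R_r\le\one_E\,\cE(\psi)$.

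Call a pair $\{x,y\}$ with $|x|\le|y|$ \emph{short} if $|x-y|\le|x|/10$. If $g_i$ varies along a short pair, then $\rho_i<|x|\le|y|<\rho_{i+1}$. So at most one $g_i$ varies along it. By Lemma~\ref{lem:compose}, the energy of $g_i$ on short edges has mean at most
\[
\frac{2\pi}{a-\log4}\Big((1+\delta)\frac{\pi\beta\mathsf B}{2\gamma'}(ia)^{\gamma'}+C_{a,\delta}\log i\Big).
\]
By Lemma~\ref{lem:corrector}(1), this energy is independent of the edges touching $B(0,K)$, and hence of $E$.

The other pairs have $|x-y|\ge|y|/11$. If both $g_i$ and $g_{i'}$ vary along such a pair, with $i\le i'$, then $|x|<\rho_{i+1}$ and $|y|>\rho_{i'}$. The expected number of such open edges is at most $C_ae^{-2a(i'-i)}$. So these edges contribute at most $C_a\sum_ic_i^2$ to $\bE\,\cE(\psi)$.

We have $\sum_ic_i^2i^{\gamma'}=(\sum_ii^{-\gamma'})^{-1}\sim(1-\gamma')(u/a)^{\gamma'-1}$, and $\bP(E)\to\theta$ as $K\to\infty$. Thus, for large $r$,
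\[
\bE[1/R_r]\le(1+\eps)\,\pi^2\beta\theta\,\frac{1-\gamma'}{\gamma'}\,\mathsf Bu^{\gamma'-1}.
\]
Since $(R+R')^{-1}\le\frac14(1/R+1/R')\one_{\{R,R'<\infty\}}$,
\[
\kappa(r)\le\tfrac12\bP(E)\,\bE[1/R_r]\le(1+2\eps)\,\frac\gamma{1-\gamma}\cdot\frac{1-\gamma'}{\gamma'}\,\mathsf Bu^{\gamma'-1}.
\]
For small $\eps$ this closes the induction.
\end{proof}

\begin{prop}\label{prop:down}
For $0<\gamma'<\gamma$ and $r\ge e$ we have $\kappa_*(r)\ge cu^{\gamma'-1}$. Moreover, for each $\eps>0$ and large $r$, there is an event $\cG\subseteq\{0\in\cC_\infty\}$ of probability at least $\theta-\eps$ with $\bE[R_r\mid\cG]\le Cu^{1-\gamma'}$.
\end{prop}

\begin{proof}
Assume $\kappa_*(t)\ge\mathsf B^{-1}(\log t)^{\gamma'-1}$ for $e\le t\le r/2$. Fix $\tau<(1-\gamma')/4$ and small $\delta,\eps>0$. We apply Proposition~\ref{prop:emb} in $Q=\square_{4r}$. Choose $u_i=u_0(1+\delta)^i$, $0\le i\le I$, with $u_I=u$ and $u_0\asymp u^{2\tau}$, and put $r_i=e^{u_i}$. Note that $I=O(\log u)$.

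For $i<I$ let $J_i(y)=h_i(|y|)\,y/(2\pi|y|^2)$. Here $h_i$ rises linearly from $0$ to $1$ on $[r_i,2r_i]$, falls linearly back to $0$ on $[r_{i+1}/8,r_{i+1}/4]$, and is otherwise constant. Then $\int|J_i|^2\le\delta u_i/(2\pi)$. Also, $\nabla^*J_i$ is a probability density on the outer ring minus one on the inner ring.

Let $j_i,\varsigma_i,\varphi_i$ be given by Lemma~\ref{lem:moll} for $J_i$ and the range of lengths $(r_-,r_i/4)$. By the induction hypothesis, $\varsigma_i\ge(1-o(1))\frac{\pi\beta}{2\mathsf B\gamma'}u_i^{\gamma'}$. The $j_i$ have disjoint supports. So for $j=\sum_ij_i/\varsigma_i$ we can take
\[
V=\sum_{i<I}\frac{\delta u_i}{2\pi\varsigma_i}\le(1+\delta+o(1))\,\frac{\mathsf B\gamma'}{\pi^2\beta(1-\gamma')}\,u^{1-\gamma'}.
\]

Let $\cG$ be $\cG_K\cap\cG_K'$ minus the negligible event of Proposition~\ref{prop:emb}, with $K$ large. We include in that event the existence of an irregular subcube of $Q$ of side at least $N(4r)$. On $\cG$, the bounds \eqref{eq:coarse} and \eqref{eq:chain} give
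\[
\Big|\int(\nabla^*J_i)(F*\varphi_i)-\big(f_{\square_{r_{i+1}}}-f_{\square_{r_i}}\big)\Big|\le C\cE(f)^{1/2}.
\]
Let $f(0)=1$ and let $f$ vanish outside $B(0,r)$. Sum over $i$, and use Proposition~\ref{prop:emb} and \eqref{eq:ends}. We get $1\le((ZV)^{1/2}+C_Ku_0+CI)\cE(f)^{1/2}$. That is,
\[
R_r^{1/2}\le(ZV)^{1/2}+C_Ku^{2\tau}\qquad\text{on }\cG .
\]

The event $\cG_K$ depends only on edges of bounded length, so $\bE[Z\one_{\cG}]\le(1+o(1))\bP(\cG_K)$. For large $K$ and $r$, both $\bP(\cG_K)$ and $\bP(\cG)$ are as close to $\theta$ as we wish. Hence $\bE[R_r\mid\cG]\le(1+\eps)V+o(u^{1-\gamma'})$. By Jensen's inequality,
\[
\kappa_*(r)\ge\frac{\bP(\cG)^2}{T(r)+2\bE[R_r\mid\cG]}\ge\big(1-C(\eps+\delta)\big)\,\frac\gamma{1-\gamma}\cdot\frac{1-\gamma'}{\gamma'}\,\mathsf B^{-1}u^{\gamma'-1}.
\]
For small $\eps$ and $\delta$ this closes the induction. Once $\mathsf B$ is fixed, the same argument gives the second claim for every $\eps$.
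\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Since $\kappa_*(r)\le\kappa(r)$, the two propositions give $\kappa(r)=u^{\gamma-1+o(1)}$, and so $\sigma(r)=u^{\gamma+o(1)}$. The statement about $R_r$ follows from them by Markov's inequality.
\end{proof}

For $T\ge1$ we have $(1+R+R')^{-1}-(T+R+R')^{-1}\le T/(RR')$. Therefore $\kappa(r)-\kappa_*(r)\le T(r)\,\bE[1/R_r]^2\le u^{2\gamma-2+o(1)}$. It follows that
\begin{equation}\label{eq:star}
\kappa_*(r)/\kappa(r)\to1,
\end{equation}
which is also true, trivially, when $s<2d$.

\section{The Sobolev inequality and the limit profile}\label{sec:final}

Put $\cD_n(f)=\cE_{\cC_n}(f)/\Sigma_n$, and extend functions on $\cC_n$ by zero. We identify a function $g$ on $\square$ with $g(\cdot/n)$. Let $\Pi_k$ be the conditional expectation given the tiles of depth $k$, in $L^2(\pi_n)$ or in $L^2(\square)$.

In the stable regime a \emph{test field} is a continuous antisymmetric function $J$ on the closure of $\square^2$ that vanishes near the diagonal. We then put $\|J\|^2=\frac12\iint J^2|x-y|^{-s}$ and define the continuous function $\nabla^*J$ by
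\[
\int u\,\nabla^*J=\frac12\iint J(x,y)\big(u(y)-u(x)\big)|x-y|^{-s}.
\]
In the other regimes a test field is a smooth vector field with compact support in the interior of $\square$, and $\|J\|^2=\int|J|^2$. In all cases
\begin{equation}\label{eq:dual}
\cA(u)=\sup_J\Big\{2\int u\,\nabla^*J-\|J\|^2\Big\},\qquad u\in L^2(\square).
\end{equation}

\begin{cor}\label{cor:field}
Let the regime be stable or critical, and let $J$ be a test field. Let $Q$ be a cube of side $L$, identified with $\square$ by scaling. There is $Z$ with $\bE Z\le1+o(1)$ and $\bP(Z>m)\le Ce^{-c\sqrt m}$ such that, outside a negligible event, for all $f$,
\[
\Big(\int_\square F\,\nabla^*J\Big)^2\le Z\,\|J\|^2\,\cE_Q(f)/\Sigma_L .
\]
\end{cor}

\begin{proof}
In the stable regime apply Proposition~\ref{prop:emb} with $j$ the rescaled $J$ and $V=\Sigma_L\|J\|^2$.

In the critical regime use Lemma~\ref{lem:moll} with the rescaled $J$, the range $(r_-,L/N(L))$ and $V=\varsigma L^d\|J\|^2$. Take $\tau<\gamma$ if $d=2$. The omitted lengths contribute $O((\log L)^\tau+\log N(L))=o(\sigma(L))$ to $\sigma(L)$. So $\varsigma\sim\sigma(L)$ by \eqref{eq:star}. This gives the claim with $F*\varphi$ in place of $F$. By \eqref{eq:coarse}, removing the convolution changes the integral by at most $CN(L)^{-1}L^{1-d/2}\cE_Q(f)^{1/2}$. This is $o(1)(\cE_Q(f)/\Sigma_L)^{1/2}$, since $\sigma(L)\le C\log L$.
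\end{proof}

\subsection{The Sobolev inequality}

\begin{thm}\label{thm:sob}
There are $\nu>2$, $c>0$ and random variables $W_n$, bounded in probability, such that for all $f$ on $\cC_n$ and all $k\ge0$,
\[
\|f-\pi_n(f)\|_{L^\nu(\pi_n)}^2\le W_n\cD_n(f),\qquad\|f-\Pi_kf\|_{L^2(\pi_n)}^2\le W_n(2^{-ck}+n^{-c})\cD_n(f).
\]
\end{thm}

\begin{proof}
Let $\alpha'=\min(\alpha,1)$. Since $\sigma(r)/\log r$ is non-increasing, in all regimes $\Sigma_n/\Sigma_L\le C(n/L)^{d-\alpha'}$ for $2\le L\le n$. Fix $\nu>2$ with $d(1-2/\nu)\le\alpha'/2$. Let $L_k=2^{-k}n$, and choose $k_1$ with $L_{k_1}$ about $n^{\alpha'/(8d)}$. Let $F$ be the coarse-graining of $f$ with tile side about $N(n)$. It is a coarse-graining in every tile of depth at most $k_1$.

Fix a smooth probability density $\zeta$ supported in $(-\frac18,\frac18)^d$. For a tile $Q$, let $\zeta_Q$ be its rescaling to $Q$ and put $\Phi_Q=\int\zeta_QF$. W.h.p.\ each $\Phi_Q$ with $Q$ of depth at most $k_1$ is an average of $f$ over $\cC(Q)$, with weights at most $C/|Q|$. We claim that there is $W$, bounded in probability, such that for all tiles $Q$ of depth $k<k_1$ and all children $Q'$ of $Q$,
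\begin{equation}\label{eq:child}
(\Phi_{Q'}-\Phi_Q)^2\le W(k+1)^2\,\cE_Q(f)/\Sigma_{L_k}.
\end{equation}
In the diffusive regime this is Proposition~\ref{prop:poinc}(1). Otherwise rescale $Q$ to $\square$ and write $\zeta'$ for the image of $\zeta_{Q'}$. Then $\zeta'-\zeta=\nabla^*J$ for a test field $J$. In the critical regime this holds because $\zeta'-\zeta$ is smooth, compactly supported and of mean zero. In the stable regime the two supports are disjoint, and we take $J(x,y)=|x-y|^s(\zeta(x)\zeta'(y)-\zeta'(x)\zeta(y))$. The claim follows from Corollary~\ref{cor:field}, since $\sum_k2^{dk}e^{-c\sqrt w(k+1)}\to0$ as $w\to\infty$.

Let $\Phi_k$ be the step function equal to $\Phi_Q$ on each tile $Q$ of depth $k$. By \eqref{eq:child} and $\sum_Q\cE_Q(f)^{\nu/2}\le\cE_{\cC_n}(f)^{\nu/2}$,
\begin{equation}\label{eq:level}
\|\Phi_{k+1}-\Phi_k\|_{L^\nu(\square)}^2\le2^{-2dk/\nu}W(k+1)^2\frac{\Sigma_n}{\Sigma_{L_k}}\cD_n(f)\le CW(k+1)^22^{-k\alpha'/2}\cD_n(f).
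\end{equation}
Take the partition $(D_q)$ of Theorem~\ref{thm:alloc}(2) at depth $k_1$. For $k\le k_1$, let $\hat\Phi_k$ equal on $D_q$ the value of $\Phi_k$ on $q$. Both $\pi_n(D_q)$ and $\pi_n(q)$ are at most $C2^{-dk_1}$. So \eqref{eq:level} also holds in $L^\nu(\pi_n)$, for $\hat\Phi$ as well as for $\Phi$. By \eqref{eq:crude},
\[
\|f-\hat\Phi_{k_1}\|^2_{L^\nu(\pi_n)}\le CL_{k_1}^{2d}\,n^{-2d/\nu}\,\Sigma_n\cD_n(f)\le Cn^{-\alpha'/4}\cD_n(f).
\]
Summing over levels, $\|f-\hat\Phi_k\|^2_{L^\nu(\pi_n)}\le C(W+1)(2^{-ck}+n^{-c})\cD_n(f)$. For $k=0$ this gives the first inequality. The functions $\hat\Phi_k$ and $\Phi_k$ differ only on a set of $\pi_n$-measure $O(n^{-c})$. So H\"older's inequality gives the second inequality for $k\le k_1$. Its left side decreases in $k$, which covers $k>k_1$.
\end{proof}

Let $(P^n_t)$ be the semigroup of $\cD_n$ on $L^2(\pi_n)$. Let $G_n=\int_0^\infty(P_t^n-\Pi_0)\,dt$ be its Green operator, and let $G$ be that of $\cA$. We run Nash's argument. For a probability density $h$, the function $y(t)=\|P^n_th-1\|_2^2$ satisfies $y'=-2\cD_n(P_t^nh)$. Interpolating between $L^1$ and $L^\nu$ gives $y'\le-cy^{2-2/\nu}/W_n$. Also $y'\le-2y/W_n$. Therefore
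\begin{equation}\label{eq:ultra}
\|P_t^nh-1\|_2^2\le(CW_n/t)^{\nu/(\nu-2)},
\end{equation}
and $\|G_n\|_{\infty\to\infty}$ is bounded in probability.

By the Sobolev embedding, \eqref{eq:ultra} also holds for $P_t$ with a constant in place of $W_n$, and $G$ is compact. It follows that $\mathsf d$ is continuous and tends to $0$ at infinity. It tends to $1$ at $0$, by the strong continuity of $P_t$ on $L^1$. It is strictly decreasing because the kernel of $P_t$ is bounded below by a positive constant. In the stable regime this lower bound holds because $\cA-c\operatorname{Var}$ is again a Dirichlet form for small $c$.

\subsection{Convergence of the Green operator}

\begin{lem}\label{lem:avg}
Let $f_n$ be random functions on $\cC_n$ with $\cD_n(f_n)$ and $\|f_n\|_\infty$ bounded in probability, and let $F_n$ be their coarse-grainings. Let $g$ be continuous on the closure of $\square$, and let $h$ be an integrable stationary field vanishing off $\cC_\infty$. Then, in probability,
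\[
\int_\square gF_n-\pi_n(gf_n)\to0,\qquad n^{-d}\sum_{x\in\cC_n}g(x/n)h(x)f_n(x)-\bE[h(0)]\,\pi_n(gf_n)\to0 .
\]
\end{lem}

\begin{proof}
For fixed $k$, both statements hold with $\Pi_kf_n$ in place of $f_n$, by the ergodic theorem and Corollary~\ref{cor:basic}. By Theorem~\ref{thm:sob}, $f_n-\Pi_kf_n$ is small in $L^2(\pi_n)$ for large $k$. Its coarse-graining is then small in $L^2(\square)$, by Jensen's inequality. For the second statement truncate $h$, using that $\|f_n-\Pi_kf_n\|_\infty\le2\|f_n\|_\infty$.
\end{proof}

\begin{prop}\label{prop:green}
For every dyadic step function $g$, we have $\Gamma_n(g):=\pi_n(g\,G_ng)\to\Gamma(g):=\int g\,Gg$ in probability.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $J$ be a test field and $g'=\nabla^*J$. We show that there are $Z_n\ge0$ with $\limsup\bE Z_n\le\|J\|^2$ and $\Gamma_n(g')\le Z_n+o(1)$ in probability. The function $f_n=G_ng'$ satisfies the hypotheses of Lemma~\ref{lem:avg}, and $\pi_n(g'f_n)=\cD_n(f_n)=\Gamma_n(g')$. So it suffices to prove
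\begin{equation}\label{eq:goal}
\pi_n(g'f_n)\le(Z_n\cD_n(f_n))^{1/2}+o(1).
\end{equation}
In the stable and critical regimes this follows from Corollary~\ref{cor:field} and Lemma~\ref{lem:avg}.

In the diffusive regime put $\iota(x,y)=\frac12(J(x/n)+J(y/n))\cdot\Psi(x,y)$. By (D1) and dominated convergence, $Z_n=\sigma^{-1}n^{-d}\sum_{e\subset\Lambda_n}\iota_e^2$ has mean tending to $\|J\|^2$. Since $\Psi$ is divergence-free, $\sum_y\iota(x,y)=\frac12\sum_y(J(y/n)-J(x/n))\cdot\Psi(x,y)$. Hence, for $x\in\Lambda_n$,
\[
n\sum_{y\in\Lambda_n}\iota(x,y)=\sum_{i,k}\partial_kJ_i(x/n)\,h_{ik}(x)+O\Big(\sum_z|z|\min(1,|z|/n)\,|\Psi(x,x+z)|\Big),
\]
where $h_{ik}(x)=\frac12\sum_zz_k\Psi_i(x,x+z)$. The error term includes the edges leaving $\Lambda_n$: on these $\iota$ vanishes unless the length is at least $cn$. The error has mean $o(1)$, and $\bE h_{ik}=\sigma\delta_{ik}$. Summation by parts and Lemma~\ref{lem:avg} give
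\[
n^{1-d}\sum_{e\subset\cC_n}\iota_e\nabla_ef_n=\sigma\,\pi_n(g'f_n)+o(1).
\]
By Cauchy--Schwarz the left side is at most $\sigma(Z_n\cD_n(f_n))^{1/2}$. This proves \eqref{eq:goal}.

\emph{Step 2.} We may assume that $\int g=0$ and $\Gamma(g)=1$. Note that $\Gamma_n(g)=\sup_f\operatorname{Cov}_{\pi_n}(g,f)^2/\cD_n(f)$. Along a subsequence, $(\Gamma_n(g),W_n)$ converges in law to some $(X,W)$. Let $\eps>0$.

Smooth functions are dense in the domain of $\cA$, so there is a smooth $u$ with $\int gu=1$ and $\cA(u)\le1+\eps$. The functions $f_n$ of Proposition~\ref{prop:test} give $1/\Gamma_n(g)\le(1+o(1))\cD_n(f_n)$ in probability. Using $\bar\Sigma_n\le C\Sigma_n$ and Fatou's lemma, and letting $\eps\to0$, we obtain $\bE[1/X]\le1$.

By \eqref{eq:dual} and the Fenchel--Moreau theorem, on mean-zero functions $\Gamma$ is the lower semicontinuous hull of the convex function $g\mapsto\inf\{\|J\|^2:\nabla^*J=g\}$. So there is a test field with $\|J\|^2\le1+\eps$ and $\|\nabla^*J-g\|_2\le\eps$. Since $\|G_n\|_{2\to2}\le W_n$, Step 1 gives
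\[
\Gamma_n(g)^{1/2}\le Z_n^{1/2}+\eps W_n^{1/2}+o(1).
\]
Hence $\bE(X^{1/2}-\eps W^{1/2})_+^2\le1+\eps$. Letting $\eps\to0$ gives $\bE X\le1$. Thus $\bE[X+1/X]\le2$, which forces $X=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The walk has Dirichlet form $\cE_{\cC_n}$ divided by the total degree of $\cC_n$. By Corollary~\ref{cor:basic}, its semigroup at time $t\,t_n$ is $P^n_{(1+o(1))t}$. Since $\mathsf d$ is continuous and $\mathsf d_n$ is monotone, we may work with $P^n_t$. We fix a large $w$ and argue on the event $\{W_n\le w\}$.

By Theorem~\ref{thm:sob}, $\|G_n-\Pi_kG_n\Pi_k\|\le2w(2^{-ck}+n^{-c})^{1/2}$. By compactness, $\|G-\Pi_kG\Pi_k\|\to0$. By Proposition~\ref{prop:green} and polarisation, for fixed $k$ the finite matrix of $\Pi_kG_n\Pi_k$ converges in probability to that of $\Pi_kG\Pi_k$. Hence $\|G_n\|\to\|G\|=1/\lambda_1$, which is the statement about $T_{\rm rel}$.

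Fix $t>0$. We have $P_t^n-\Pi_0=\phi(G_n)$ and $P_t-\Pi_0=\phi(G)$, where $\phi(\lambda)=e^{-t/\lambda}$ and $\phi(0)=0$. Approximating $\phi$ by polynomials shows that $A\mapsto\phi(A)$ is uniformly norm-continuous on bounded sets of non-negative operators. So in both cases $\phi(\Pi_kG_n\Pi_k)$ and $\phi(\Pi_kG\Pi_k)$ approximate the semigroups in norm for large $k$.

Let $h$ and $\tilde h$ be probability densities on $\cC_n$ and on $\square$ that give the same mass to each tile of depth $k$. We conclude that, uniformly over such pairs and with $o(1)\to0$ in probability,
\begin{equation}\label{eq:compare}
\Big|\,\|P_t^nh-1\|_1-\|P_t\tilde h-1\|_1\Big|\le(\eps_k+o(1))\big(\|h\|_2+\|\tilde h\|_2\big),
\end{equation}
where $\eps_k\to0$ depends only on $w$ and $t$.

Dyadic step densities are $L^1$-dense among probability densities. Fix one, $\tilde h$, that nearly attains $\mathsf d(t)$, and apply \eqref{eq:compare} with $k$ large. This gives $\mathsf d_n(t\,t_n)\ge\mathsf d(t)-o(1)$.

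For the upper bound, start the walk anywhere and let $h$ be its density at time $\delta$. By \eqref{eq:ultra}, $\|h\|_2\le C(w,\delta)$. Let $\tilde h$ be the step density of depth $k$ with the same masses, so that $\|\tilde h\|_2\le2\|h\|_2$ w.h.p. Then \eqref{eq:compare} gives $\mathsf d_n((t+\delta)t_n)\le\mathsf d(t)+o(1)$. As $\delta$ is arbitrary and $\mathsf d$ is continuous, $\mathsf d_n(t\,t_n)\to\mathsf d(t)$. The statement about $T_{\rm mix}(\eps)$ follows because $\mathsf d$ is strictly decreasing.\qed

\section{The diffusive regime for $d=1$}\label{sec:d1}

Let $d=1$ and $s>2$, with all nearest-neighbour edges open. For $s\le3$ the coordinate field has infinite norm, so we must construct $\Psi$ and $\chi$ differently. Call $\{x,x+1\}$ a \emph{cut edge} if no other open edge joins $(-\infty,x]$ to $[x+1,\infty)$. Since $\sum_{z\ge2}z\,\bp_{0z}<\infty$, cut edges have positive density, and they divide the graph into finite networks in series.

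Send a unit current through this chain, and let $H$ be its potential, increasing across cut edges and with $H(0)=0$. Then $H$ has stationary increments, and $|\nabla_eH|\le1$ on open edges. Put $1/\sigma=\bE H(1)$. By the ergodic theorem $H(x)/x\to1/\sigma$. Thus $1/\sigma$ is the resistance per unit length, and it is positive because each cut edge has resistance one.

Let $\Psi=\sigma\nabla H$ on open edges and $\chi(x)=\sigma H(x)-x$. Then (D2) holds, and $\Psi$ is divergence-free. The energy of $H$ between two cut edges equals its increase between them, so $\|\Psi\|^2=\sigma^2/\sigma=\sigma$. The sum $\frac12\sum_z\bE[z\Psi(0,z)]$ converges absolutely. It is the mean flux of $\Psi$ across the point $\frac12$, which is $\sigma$. So (D1) holds too, and the preceding sections apply unchanged.

\end{document}
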